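\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\inv}{^{-1}}
\newcommand{\lex}{\times_{\mathrm{lex}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclarePairedDelimiter{\set}{\{}{\}}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{pr}[defin]{Proposition}
\newtheorem{co}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{eg}[defin]{Example}
\newtheorem{rem}[defin]{Remark}
\newtheorem{fact}[defin]{Fact}
\newtheorem{question}[defin]{Question}
\newtheorem{claim}{Claim}[defin]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}

\title{The Word Problem for free representable lattice-ordered groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
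\maketitle

\begin{abstract}
We prove that the equational theory of linearly ordered groups is undecidable, already in two variables. Equivalently, the free representable lattice-ordered group of rank two has unsolvable word problem. The equational theories of weakly abelian lattice-ordered groups, of linearly ordered monoids, and of semilinear residuated lattices are undecidable too.

The proof also yields a finite subset of the free group of rank two which is positive in some bi-invariant order, but in no computable one. For soluble ordered groups we find the exact threshold: the equational theory is decidable up to derived length two, and undecidable from three onwards.
\end{abstract}

\tableofcontents
\bigskip

Anyone who has checked the triangle inequality by splitting into cases has run an algorithm. An identity between expressions built from sums, differences, maxima and minima fails precisely when one of finitely many systems of strict linear inequalities has a solution, and this can be tested mechanically. The splitting into cases does not need commutativity. It works in every \emph{ordered group}, that is, every group with a linear order invariant under multiplication on both sides. Free groups, torsion-free nilpotent groups and pure braid groups all carry such orders, and it is natural to ask whether the rest of the algorithm survives as well.

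This is the question of whether the \emph{equational theory} of ordered groups is decidable. The variety generated by ordered groups, with $\min$ and $\max$ among the operations, is that of \emph{representable} lattice-ordered groups (henceforth, \emph{$\ell$-groups}), so the question is also known as the word problem for free representable $\ell$-groups. In a third guise, it asks for an algorithm telling whether finitely many given elements of a free group can be made simultaneously positive by some order. See~\cite{CM,MPT} for these formulations and their role in algebra and proof theory.

The neighbouring problems have been settled. The abelian case is $\mathsf{coNP}$-complete~\cite{Weispfenning}. For arbitrary $\ell$-groups, Holland and McCleary solved the word problem in the free objects in 1979~\cite{HM}; correspondingly, one can decide whether a finite subset of a free group is positive in some \emph{one-sided} order~\cite{CS,CM}. In the presence of defining relations, on the other hand, the answers are negative: Glass and Gurevich found a finitely presented $\ell$-group with unsolvable word problem~\cite{GG}, and Bludov and Glass a finitely presented orderable group with the same property~\cite{BG}. As the case of $\ell$-groups shows, results of this second kind need not say anything about identities and, as far as we know, the question for ordered groups has remained open. We answer it in the negative.

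\begin{alphthm}[Theorem~\ref{thm:two}]\label{athm:main}
The set of two-variable identities true in all ordered groups is $\Sigma^0_1$-complete. In particular, free representable $\ell$-groups of rank at least two have unsolvable word problem.
\end{alphthm}

The difficulty is that the failure of an identity only provides \emph{strict inequalities}, while simulating a computation calls for \emph{equations}. Our way around this has a parallel in the work of Dobrowolski and Mennuni on ordered abelian groups with an automorphism $\sigma$. To prove their Intermediate Value Property~\cite[Section~4]{DM}, they trace sign changes of linear combinations of iterates of $\sigma$ to the edge of an invariant convex subgroup, and then insert new Archimedean classes on which $\sigma$ acts in a prescribed way. In our setting, a sign change of $\sigma(x)-x$ can be imposed by strict inequalities, and we use one to force the existence of an invariant convex subgroup. Further strict inequalities then say that certain equations hold modulo this subgroup. Conversely, all of these inequalities can be satisfied by inserting four Archimedean classes at the bottom of any ordered group where the equations hold. This is carried out in Section~\ref{sec:strict}.

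In Section~\ref{sec:machines} we simulate a register machine in an ordered group of triangular matrices. The coding of the machine by affine maps is in the style of Conway~\cite{Conway}, the shape of the group is borrowed from Abels~\cite{Abels}, and the idea of running machines in soluble groups goes back to Kharlampovich~\cite{Kh}, whose groups have torsion and hence cannot be ordered. The two constructions are combined in Section~\ref{sec:undec}. Since the first one needs neither inverses nor cancellation, we obtain more than a statement about groups. Recall that an ordered group is \emph{weakly abelian} iff $b\inv ab\le a^2$ whenever $a\ge 1$.

\begin{alphthm}[Theorem~\ref{thm:classes}]\label{athm:classes}
There is a finitely generated, weakly abelian ordered group $G_0$, soluble of derived length at most three, such that every class of linearly ordered monoids containing $G_0$ has undecidable equational theory.
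\end{alphthm}

This applies to the class of all linearly ordered monoids, which is known to satisfy fewer identities than that of ordered groups~\cite{CGMS}. It also applies to \emph{semilinear residuated lattices}, the algebras underlying non-commutative fuzzy logic~\cite{MPT}. To our knowledge, these decision problems were open as well.

Our construction has a consequence for computable orders. Darbinyan showed that an orderable group with solvable word problem may have no computable order~\cite{Darbinyan}. Free groups have plenty of them, but finitely many inequalities suffice to rule them all out.

\begin{alphthm}[Theorem~\ref{thm:noncomp}]
There is a finite subset of the free group $F_2$ which is positive in some order of $F_2$, but in no computable one.
\end{alphthm}

Finally, Section~\ref{sec:metab} shows that the derived length in Theorem~\ref{athm:classes} is optimal. It depends only on Section~\ref{sec:prelim}, and proceeds by reduction to a theorem of Einsiedler, Mouat and Tuncel~\cite{EMT}, a route taken by Dong~\cite{DongMeta} for other problems on metabelian groups.

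\begin{alphthm}[Theorem~\ref{thm:threshold}]
The equational theory of soluble ordered groups of derived length at most $d$ is decidable if and only if $d\le 2$.
\end{alphthm}

\section{Preliminaries}\label{sec:prelim}

We write $\omega$ for the set of non-negative integers, $a^b$ for $b\inv ab$, and $[a,b]$ for $a\inv b\inv ab$. Hardness and completeness refer to many-one reductions.

\subsection{Ordered groups and monoids}

An \emph{ordered monoid} is a monoid with a linear order such that $a\le b$ implies $cad\le cbd$. An \emph{ordered group} is an ordered monoid which is a group, and by an \emph{order} of a group we always mean one making it an ordered group. Free groups and free metabelian groups admit orders, see~\cite{BMR}. All of our ordered groups will be built in the following standard way.

\begin{rem}\label{rem:series}
Let $G=N_0\supseteq\dots\supseteq N_r=\set 1$ be normal subgroups of $G$, and suppose that each $N_i/N_{i+1}$ has an order invariant under conjugation by $G$. We obtain an order of $G$ by declaring $a\in N_i\setminus N_{i+1}$ positive iff its class in $N_i/N_{i+1}$ is. If, in every factor, all $G$-conjugates of each positive $a$ are strictly below $a^2$, then $G$ is weakly abelian.
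\end{rem}

A special case is the \emph{lexicographical product} $G\lex K$, in which the first coordinate dominates. If $G$ and $K$ are weakly abelian, then so is $G\lex K$. Indeed, in a weakly abelian group $a>1$ implies the strict inequality $a^b<a^2$, since $a^b=a^2$ would give $a^{b^2}=a^4$.

\subsection{Identities and systems}

We view ordered monoids as algebras in the language $\set{\cdot,1,\wedge,\vee}$, where $\wedge$ is the minimum and $\vee$ the maximum. For ordered groups we add the inverse. An \emph{identity} is a universally quantified equality of terms, and $p\le q$ abbreviates $p\vee q=q$. The \emph{equational theory} of a class is the set of identities true in all of its members, or equivalently in the variety it generates. In particular, two terms are equal in a free representable $\ell$-group if and only if they agree on all ordered groups.

\begin{defin}
\leavevmode
\begin{enumerate}
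\item A \emph{system} is a finite set of inequalities $p\le q$ or $p<q$, where $p,q$ are monoid words. An equation stands for two weak inequalities.
\item A system is \emph{strict} iff all of its inequalities are strict.
\item A \emph{group system} is a system whose variables come in pairs $\xi,\xi'$, and which contains the equations $\xi\xi'=\xi'\xi=1$ for each pair.
\end{enumerate}
\end{defin}

When describing a group system we use group words, reading $\xi\inv$ as $\xi'$, and leave the equations above implicit.

\begin{lemma}\label{lemma:identity}
Given a non-empty strict system $\Delta=\set{p_i<q_i: i<n}$, take new variables $\eta_i$ and let $\varepsilon(\Delta)$ be the identity
\[
\bigwedge_{i<n}\eta_iq_i\le\bigvee_{i<n}\eta_ip_i.
\]
If $\varepsilon(\Delta)$ fails in an ordered monoid $M$, then $\Delta$ has a solution in $M$. The converse holds if $M$ is a group.
\end{lemma}
\begin{proof}
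At a tuple where the identity fails we have $\eta_ip_i<\eta_iq_i$ for all $i$, which excludes $q_i\le p_i$. Given a solution of $\Delta$ in a group, set $\eta_i\coloneqq q_i\inv$. Then the left-hand side is $1$ and the right-hand side is smaller.
\end{proof}

\begin{lemma}\label{lemma:free}
Let $F$ be a free group (resp.~a free metabelian group) and let $S\subseteq F$ be finite and non-empty. The identity $\bigwedge_{w\in S}w\le 1$ fails in some ordered group (resp.~metabelian ordered group) if and only if some order of $F$ makes every element of $S$ positive.
\end{lemma}
\begin{proof}
Right to left is clear. A failure in $G$ gives a homomorphism $\phi\colon F\to G$ with $\phi(w)>1$ for all $w\in S$. Fix any order of $F$, and pull back the order of $G\lex F$ along the embedding $w\mapsto(\phi(w),w)$.
\end{proof}

\section{Strictification}\label{sec:strict}

In this section we replace an arbitrary group system by a strict one.

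\subsection{Forcing a gap}

Let $\sigma$ be an automorphism of an additively written ordered abelian group, and suppose that $0<g<h$, that $\sigma(g)>g$, and that $\sigma(h)+g<h$. Then $\sigma(x)-x$ changes sign between $g$ and $h$, and it does so with enough margin to force $h$ above every multiple of $g$. Below, the role of $\sigma$ is played by the map $x\mapsto sxt$. We cannot require $t$ to be the inverse of $s$, but an inequality is enough.

\begin{lemma}\label{lemma:gap}
Suppose that elements $g,h,s,t$ of an ordered monoid satisfy
\begin{equation}\label{eq:gap}
1<g<h,\qquad 1<st,\qquad gs<sg,\qquad shtg<h.
\end{equation}
Then $g^n\le h$ for every $n\in\omega$.
\end{lemma}
\begin{proof}
This holds for $n=0$. If $g^n\le h$, then
\[
g^{n+1}\le g^nstg\le sg^ntg\le shtg\le h.\qedhere
\]
\end{proof}

\begin{eg}\label{eg:K}
Order $\Z^3$ lexicographically, with standard basis $b_1>b_2>b_3>0$, and let $\sigma$ be the automorphism
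\[
\sigma(b_1)=b_1-2b_2,\qquad \sigma(b_2)=b_2+b_3,\qquad \sigma(b_3)=b_3.
\]
Let $K\coloneqq\Z^3\rtimes\langle s\rangle$, where $s$ has infinite order and $sbs\inv=\sigma(b)$. The series $K\supseteq\Z^3\supseteq\langle b_2,b_3\rangle\supseteq\langle b_3\rangle\supseteq\set 1$ is central with infinite cyclic factors, so Remark~\ref{rem:series} makes $K$ a weakly abelian, metabelian ordered group.

Together with $s$, the elements $h\coloneqq b_1$, $g\coloneqq b_2$ and $t\coloneqq s\inv b_3$ satisfy~\eqref{eq:gap}. Indeed, writing $\Z^3$ additively, we have $st=b_3$, $sgs\inv=b_2+b_3$, and $shtg=b_1-b_2+b_3$.
\end{eg}

From now on, $K$ denotes this ordered group.

\subsection{Absorbing equations}

We now allow weak inequalities to fail by less than $g$, and ask strict ones to hold by more than $h$.

\begin{defin}
Let $\Gamma$ be a group system and $g,h,s,t$ new variables. The \emph{strictification} $\Gamma^*$ is the strict system consisting of~\eqref{eq:gap} and of
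\begin{enumerate}
\item $g\xi<\xi g^2$, for every variable $\xi$ of $\Gamma$, primed or not;
\item $p<qg$, for every weak inequality $p\le q$ of $\Gamma$;
\item $ph<q$, for every strict inequality $p<q$ of $\Gamma$.
\end{enumerate}
\end{defin}

\begin{thm}\label{thm:strict}
Let $\Gamma$ be a group system.
\begin{enumerate}
\item\label{point:up} If $\Gamma$ has a solution in an ordered group $G$, then $\Gamma^*$ has one in $G\lex K$.
\item\label{point:down} Given a solution of $\Gamma^*$ in an ordered monoid $M$, let $M_0$ be the submonoid generated by the values of the variables of $\Gamma$. There are an ordered group $G$ and a weakly increasing homomorphism $\theta\colon M_0\to G$ sending these values to a solution of $\Gamma$.
\end{enumerate}
\end{thm}
\begin{proof}
For~\ref{point:up}, interpret the variables of $\Gamma$ in $G\times\set 1$ by the given solution, and $g,h,s,t$ in $\set 1\times K$ as in Example~\ref{eg:K}. Since $g>1$ commutes with $\xi$, we have $g\xi<\xi g^2$. If $p\le q$ then $p<qg$. If $p<q$, then $ph<q$ because the first coordinate dominates.

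For~\ref{point:down}, identify words with their values. For $a,b\in M_0$, write $a\preceq b$ iff $a\le bg^n$ for some $n\in\omega$. This relation contains $\le$, is transitive, and is preserved by multiplication on the left. It is also preserved by multiplication on the right: if $a\le bg^n$ and $\xi$ is a variable of $\Gamma$, then
\[
a\xi\le bg^n\xi\le b\xi g^{2n}.
\]
Therefore the relation $a\preceq b\preceq a$ is a congruence, the quotient $G$ is an ordered monoid, and the projection $\theta$ is weakly increasing.

If $p\le q$ belongs to $\Gamma$, then $p<qg$, so $\theta(p)\le\theta(q)$. If $p<q$ belongs to $\Gamma$, then Lemma~\ref{lemma:gap} gives $pg^n\le ph<q$ for all $n$. Hence $q\not\preceq p$, that is, $\theta(p)<\theta(q)$. We have thus obtained a solution of $\Gamma$ in $G$. As $\Gamma$ is a group system, $G$ is generated by invertible elements, so it is a group.
\end{proof}

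\begin{rem}
Undecidability of the equational theory of ordered groups can already be deduced at this point from~\cite{BG}. A word $w$ is non-trivial in a finitely presented orderable group if and only if the defining relations, together with one of $w>1$ or $w<1$, have a solution in an ordered group. Now apply Theorem~\ref{thm:strict} and Lemma~\ref{lemma:identity}. Our finer statements need the group of the next section, and will not rely on~\cite{BG}.
\end{rem}

\section{Register machines}\label{sec:machines}

\subsection{Affine rules}

A \emph{register machine} has finitely many states and finitely many registers, each holding an element of $\omega$. Every non-halting state carries exactly one instruction. This is either ``add $1$ to register $j$ and go to state $i'$'', or ``if register $j$ is non-zero, subtract $1$ from it and go to state $i'$, otherwise go to state $i''$''. Such machines compute all partial computable functions~\cite{Minsky}. By considering the sets of those $m$ such that the $m$-th partial computable function sends $m$ to $0$, respectively to $1$, one obtains the following standard fact.

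\begin{fact}\label{fact:machine}
There are disjoint $X,Y\subseteq\omega$ and a register machine with two halting states $+$ and $-$ such that the following hold.
\begin{enumerate}
\item The set $X$ is $\Sigma^0_1$-complete, and no computable set contains $X$ and is disjoint from $Y$.
\item On input $m$, the machine halts in state $+$ if $m\in X$, halts in state $-$ if $m\in Y$, and runs forever otherwise. When it halts on an input, all registers are zero.
\end{enumerate}
\end{fact}

By an \emph{affine map} we mean a map $\Z\to\Z$ of the form $k\mapsto ck+d$, with $c,d\in\Z$ and $c\ge1$. A function on $\Z$ is \emph{sparse} iff the number of points of $[-N,N]$ where it is non-zero is $o(N)$.

\begin{lemma}\label{lemma:rules}
There are a finite set $\mathcal R$ of pairs of affine maps, a sparse function $\chi\colon\Z\to\set{-1,0,1}$, integers $n_+,n_-$, and a computable sequence of integers $(n_m)_{m\in\omega}$ with the following properties. Let $\approx$ be the least equivalence relation such that $\lambda(k)\approx\mu(k)$ for all $(\lambda,\mu)\in\mathcal R$ and $k\in\Z$.
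\begin{enumerate}
\item The function $\chi$ is constant on $\approx$-classes, and $\chi(n_\pm)=\pm1$.
\item If $m\in X$ then $n_m\approx n_+$, and if $m\in Y$ then $n_m\approx n_-$.
\item If $m\notin X$ then $\chi(n_m)\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose pairwise distinct primes $\pi_i$ for the states and $\rho_j$ for the registers. The \emph{code} of the configuration with state $i$ and register contents $(r_j)_j$ is $\pi_i\prod_j\rho_j^{r_j}$. If state $i$ carries an instruction of the first kind, put in $\mathcal R$ the pair of functions of $k$ given by $(\pi_ik,\ \pi_{i'}\rho_jk)$. For an instruction of the second kind, put in $\mathcal R$ the pairs
\[
(\pi_i\rho_jk,\ \pi_{i'}k)\qquad\text{and}\qquad\bigl(\pi_i(\rho_jk+r),\ \pi_{i''}(\rho_jk+r)\bigr)\quad\text{for }0<r<\rho_j.
\]
By unique factorisation, for $(\lambda,\mu)\in\mathcal R$ and $k\in\Z$, the integer $\lambda(k)$ is a code if and only if $\mu(k)$ is. In this case $\mu(k)$ codes the successor of the configuration coded by $\lambda(k)$, and every step of the machine arises in this way.

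Let $n_\pm\coloneqq\pi_\pm$, and let $n_m$ code the initial configuration on input $m$. Set $\chi(n)\coloneqq\pm1$ if $n$ codes a configuration from which the machine reaches the one coded by $n_\pm$, and $\chi(n)\coloneqq0$ otherwise. The three properties follow from Fact~\ref{fact:machine} and the machine being deterministic. The number of codes below $N$ is bounded by a polynomial in $\log N$, so $\chi$ is sparse.
\end{proof}

We fix these data until the end of Section~\ref{sec:undec}.

\subsection{From rules to commutators}

\begin{defin}\label{defin:Gamma}
Let $\mathcal A$ be the set of affine maps occurring in $\mathcal R$. Take variables $x,y,u,v,e$, and $a_\lambda$ for $\lambda\in\mathcal A$, and abbreviate $u_n\coloneqq u^{x^n}$ and $v_k\coloneqq v^{y^k}$. From now on, $\Gamma$ denotes the group system
\begin{gather}
[x,y]=[x,v]=[y,u]=[y,e]=[v,e]=1,\label{eq:comm}\\
[a_\lambda,x^cy]=1\quad\text{and}\quad v^{a_\lambda}=vu_d\qquad\text{for }\lambda\in\mathcal A,\ \lambda(k)=ck+d,\label{eq:affine}\\
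[a_\lambda\inv a_\mu,e]=1\qquad\text{for }(\lambda,\mu)\in\mathcal R,\label{eq:rule}\\
[u_{n_-},e]<1<[u_{n_+},e].\label{eq:signs}
\end{gather}
\end{defin}

\begin{pr}\label{pr:sound}
In every solution of $\Gamma$ in an ordered group, $[u_{n_m},e]>1$ for all $m\in X$, and $[u_{n_m},e]<1$ for all $m\in Y$.
\end{pr}
\begin{proof}
By~\eqref{eq:signs} and Lemma~\ref{lemma:rules}, it suffices to show that $[u_{\lambda(k)},e]$ and $[u_{\mu(k)},e]$ are conjugate whenever $(\lambda,\mu)\in\mathcal R$ and $k\in\Z$.

Conjugate the second equation in~\eqref{eq:affine} by $(x^cy)^k$. This fixes $a_\lambda$ and, by~\eqref{eq:comm}, sends $v$ to $v_k$ and $u_d$ to $u_{ck+d}$. Hence $v_k^{a_\lambda}=v_ku_{\lambda(k)}$, and likewise for $\mu$. Setting $b\coloneqq a_\lambda\inv a_\mu$, we obtain $v_ku_{\mu(k)}=(v_ku_{\lambda(k)})^b$, that is,
\[
u_{\mu(k)}=(v_k\inv b\inv v_k)\,u_{\lambda(k)}\,b.
\]
Both $v_k$ and $b$ commute with $e$, by~\eqref{eq:comm} and~\eqref{eq:rule}. Since $[w,e]=(e^w)\inv e$ for every $w$, it follows that $[u_{\mu(k)},e]=[u_{\lambda(k)},e]^b$.
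\end{proof}

\subsection{A triangular solution}

\begin{pr}\label{pr:model}
There are a weakly abelian ordered group $G$ of derived length at most three and a solution of $\Gamma$ in $G$ such that, for every $n\in\Z$, we have $[u_n,e]>1$ if and only if $\chi(n)=1$.
\end{pr}
\begin{proof}
Let $V\coloneqq V_1\oplus V_2\oplus V_3\oplus V_4$, where the $V_i$ are free abelian with respective bases $\set\alpha$, $\set{\beta_k:k\in\Z}$, $\set{\gamma_n:n\in\Z}$ and $\set\delta$. Endomorphisms act on the right, so $PQ$ means ``first $P$, then $Q$''. We regard elements of $\Hom(V_i,V_j)$ as endomorphisms of $V$ vanishing on the summands other than $V_i$. Let $x$ be the automorphism $\gamma_n\mapsto\gamma_{n+1}$ and $y$ the automorphism $\beta_k\mapsto\beta_{k+1}$, each fixing the remaining basis vectors. They generate a group $T\cong\Z^2$.

For an affine map $\lambda$, let $A_\lambda\in\Hom(V_2,V_3)$ be given by $\beta_k\mapsto\gamma_{\lambda(k)}$. The $A_\lambda$ are linearly independent, because finitely many distinct affine maps take distinct values at every large $k$. For $i<j$, define subgroups $L_{ij}\subseteq\Hom(V_i,V_j)$ as follows.
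\begin{itemize}
\item For $j=2,3,4$, let $L_{1j}\coloneqq\Hom(V_1,V_j)$.
\item Let $L_{23}\coloneqq\bigoplus_cL_{23}^c$, where $c$ ranges over the slopes of the maps in $\mathcal A$, and $L_{23}^c$ is spanned by the $A_\lambda$ for all affine $\lambda$ of slope $c$.
\item For $i=2,3$, identify $\Hom(V_i,V_4)$ with the group of functions $\Z\to\Z$ by means of the given bases, and let $L_{i4}$ consist of the sparse functions.
\end{itemize}
Precomposing a sparse function with an affine map yields a sparse function, so $L_{23}L_{34}\subseteq L_{24}$. It follows that $L\coloneqq\bigoplus_{i<j}L_{ij}$ is closed under products. Clearly $L^4=0$. Call $L_{12}$, $L_{13}$, $L_{14}$, $L_{24}$, $L_{34}$ and the $L_{23}^c$ the \emph{pieces} of $L$.

\begin{claim}
Every piece is stable under conjugation by $T$, and has a $T$-invariant order in which all $T$-conjugates of each positive $P$ are strictly below $2P$.
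\end{claim}
\begin{proof}[Proof of Claim]
The piece $L_{14}$ is generated by $Z\colon\alpha\mapsto\delta$ and is fixed pointwise by $T$. We order it so that $Z>0$.

Every other piece is a $\Z[z,z\inv]$-module on which $x$ and $y$ act as powers of $z$. On $L_{23}^c$, let $z$ send $A_\lambda$ to $A_{\lambda+1}$; then $x$ acts as $z$ and $y$ as $z^{-c}$. On each of the remaining pieces, one of $x,y$ acts trivially and the other one acts as a shift, which we take as $z$.

These modules are torsion-free. Indeed, $L_{12}$, $L_{13}$ and the $L_{23}^c$ are free of rank one. A sparse function vanishes on arbitrarily long intervals, so if it satisfies a non-trivial linear recurrence then it vanishes on all of $\Z$. This takes care of $L_{24}$ and $L_{34}$.

Hence each of these pieces embeds in a $\mathbb Q(z)$-vector space. Order the field $\mathbb Q(z)$ so that $z-1$ is a positive infinitesimal, and order the vector space lexicographically with respect to a linearly ordered basis. We conclude because $0<z^j<2$ for all $j\in\Z$.
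\end{proof}

Let $G\coloneqq(1+L)\rtimes T$, a group of automorphisms of $V$. We have $G'\subseteq1+L$, then $G''\subseteq1+L^2$, and finally $G'''\subseteq1+L^4=\set1$.

List the pieces as $P_1,\dots,P_r$, in such a way that the difference $j-i$ of their lower indices is non-decreasing, and put $I_l\coloneqq P_l\oplus\dots\oplus P_r$ and $I_{r+1}\coloneqq0$. Then $LI_l+I_lL\subseteq I_{l+1}$. So the subgroups $N_l\coloneqq1+I_l$ are normal in $G$, the factor $N_l/N_{l+1}$ is $T$-equivariantly isomorphic to $P_l$, and $1+L$ acts trivially on it. Order $G/N_1\cong\Z^2$ arbitrarily. By the Claim and Remark~\ref{rem:series}, $G$ becomes a weakly abelian ordered group.

It remains to exhibit the solution. Consider the elements
\[
B\colon\alpha\mapsto\beta_0,\qquad U_n\colon\alpha\mapsto\gamma_n,\qquad E\colon\gamma_n\mapsto\chi(n)\delta
\]
of $L_{12}$, $L_{13}$ and $L_{34}$ respectively, and set
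\[
v\coloneqq1+B,\qquad u\coloneqq1+U_0,\qquad e\coloneqq1+E,\qquad a_\lambda\coloneqq1+A_\lambda.
\]
Then $u_n=1+U_n$. Equations~\eqref{eq:comm} hold because $x$ commutes with $y$ and $B$, $y$ commutes with $U_0$ and $E$, and $BE=EB=0$. If $\lambda(k)=ck+d$, then $x^cy$ acts trivially on $L_{23}^c$, and
\[
v^{a_\lambda}=1+(1-A_\lambda)B(1+A_\lambda)=1+B+U_d=vu_d,
\]
which gives~\eqref{eq:affine}. For $(\lambda,\mu)\in\mathcal R$ we have $a_\lambda\inv a_\mu=1+A_\mu-A_\lambda$. Now $E(A_\mu-A_\lambda)=0$ trivially, while $(A_\mu-A_\lambda)E=0$ because $\chi(\lambda(k))=\chi(\mu(k))$ for all $k$. This gives~\eqref{eq:rule}. Finally, from $U_n^2=E^2=EU_n=0$ we get
\[
[u_n,e]=1+U_nE=1+\chi(n)Z,
\]
which proves both~\eqref{eq:signs} and the last part of the statement.
\end{proof}

\section{Undecidability}\label{sec:undec}

\subsection{Classes of ordered monoids}

For $m\in\omega$, let $\Gamma_m$ be the group system $\Gamma\cup\set{[u_{n_m},e]\le1}$. Let $G_1$ be the subgroup generated by the solution in Proposition~\ref{pr:model}, and set $G_0\coloneqq G_1\lex K$. This ordered group is finitely generated, weakly abelian, and of derived length at most three.

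\begin{lemma}\label{lemma:dichotomy}
If $m\in X$, then $\Gamma_m^*$ has no solution in any ordered monoid. If $m\notin X$, then it has a solution in $G_0$.
\end{lemma}
\begin{proof}
If $m\in X$, then $\Gamma_m$ has no solution in any ordered group by Proposition~\ref{pr:sound}. If $m\notin X$, then $\chi(n_m)\le0$, so $\Gamma_m$ has a solution in $G_1$ by Proposition~\ref{pr:model}. In both cases we conclude by Theorem~\ref{thm:strict}.
\end{proof}

\begin{thm}\label{thm:classes}
Let $\mathcal K$ be a class of ordered monoids, possibly with further operations, such that $G_0$ embeds as an ordered monoid in some member of $\mathcal K$. Then the set of identities in the language $\set{\cdot,1,\wedge,\vee}$ which are true in $\mathcal K$ is $\Sigma^0_1$-hard.
\end{thm}
\begin{proof}
By Lemmas~\ref{lemma:dichotomy} and~\ref{lemma:identity}, the identity $\varepsilon(\Gamma_m^*)$ is true in $\mathcal K$ if and only if $m\in X$. It is computable from $m$.
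\end{proof}

A \emph{residuated chain} is an ordered monoid with binary operations $\backslash$ and $/$ such that $ab\le c$, $b\le a\backslash c$ and $a\le c/b$ are equivalent. \emph{Semilinear residuated lattices} are the members of the variety generated by residuated chains. Every ordered group is a residuated chain, with $a\backslash c=a\inv c$ and $c/b=cb\inv$.

\begin{co}\label{co:list}
Each of the following classes has a $\Sigma^0_1$-complete equational theory.
\begin{enumerate}
\item Ordered groups, or equivalently representable $\ell$-groups.
\item Weakly abelian ordered groups, or equivalently weakly abelian $\ell$-groups.
\item Ordered groups of derived length at most $d$, for each $d\ge3$.
\item Ordered monoids, and cancellative ordered monoids.
\item Semilinear residuated lattices, and cancellative ones.
\end{enumerate}
\end{co}
\begin{proof}
Each of these equational theories is that of a finitely axiomatised class of linearly ordered structures containing $G_0$. It is computably enumerable by the Completeness Theorem, and hard by Theorem~\ref{thm:classes}.
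\end{proof}

\subsection{Two variables}

To lower the number of variables we use B.~H.~Neumann's embedding of countable ordered groups in two-generator ones~\cite{Neumann}. Since we need the words involved to be independent of the group, we include the argument. For $i\ge1$, let
\[
w_i(a,b)\coloneqq\bigl[a^{b\inv},a^{b^{-2^i}}\bigr]\in F_2.
\]

\begin{lemma}\label{lemma:neumann}
For every ordered group $H$ and all $h_1,\dots,h_n\in H$, some ordered group extending $H$ contains elements $a,b$ such that $w_i(a,b)=h_i$ for $1\le i\le n$.
\end{lemma}
\begin{proof}
Order the group of functions $\phi\colon\Z\to H$ with support bounded below by the value at the least point of the support. Let $W(H)$ be its semidirect product with an infinite cyclic group $\langle c\rangle$, where $\phi^c(k)=\phi(k-1)$, ordered as in Remark~\ref{rem:series}. Identify $H$ with the ordered subgroup of functions supported at $0$. If $\phi_i(k)$ is $h_i$ for $k\ge0$ and $1$ for $k<0$, then $[c,\phi_i]=(\phi_i^c)\inv\phi_i=h_i$.

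Now work in $W(W(H))$, and call $b$ the new shift. Let $a\colon\Z\to W(H)$ send $1$ to $c$, send $2^i$ to $\phi_i$ for $1\le i\le n$, and be trivial elsewhere. A point in the supports of both $a^{b\inv}$ and $a^{b^{-2^i}}$ has the form $2^j-1=2^l-2^i$. This number is non-negative, so $l\ge i\ge1$, and then $j=0$ by parity. Hence $w_i(a,b)$ is supported at $0$, where its value is $[c,\phi_i]=h_i$.
\end{proof}

Given a strict system $\Delta$ in $n$ variables, put $\bar w\coloneqq(w_1,\dots,w_n)$ and
\[
S(\Delta)\coloneqq\set{p(\bar w)\inv q(\bar w):(p<q)\in\Delta}\subseteq F_2.
\]

\begin{rem}\label{rem:S}
If an order of $F_2$ makes $S(\Delta)$ positive, then $\bar w$ solves $\Delta$ in this ordered group. Conversely, if $\Delta$ has a solution in an ordered group, then some order of $F_2$ makes $S(\Delta)$ positive, by Lemmas~\ref{lemma:neumann} and~\ref{lemma:free}.
\end{rem}

\begin{thm}\label{thm:two}
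The set of two-variable identities true in all ordered groups is $\Sigma^0_1$-complete. Moreover, it is undecidable whether a finite subset of $F_2$ is positive in some order of $F_2$.
\end{thm}
\begin{proof}
By Lemma~\ref{lemma:dichotomy} and Remark~\ref{rem:S}, the set $S(\Gamma_m^*)$ is positive in some order of $F_2$ if and only if $m\notin X$. So, by Lemma~\ref{lemma:free}, the identity $\bigwedge_{w\in S(\Gamma_m^*)}w\le1$ is true in all ordered groups if and only if $m\in X$. Computable enumerability was noted in Corollary~\ref{co:list}.
\end{proof}

One variable is not enough, since a one-variable identity can be tested on the elements $-1,0,1$ of $\Z$.

\begin{thm}\label{thm:noncomp}
The finite set $S(\Gamma^*)$ is positive in some order of $F_2$, and every such order computes a set containing $X$ and disjoint from $Y$. In particular, no such order is computable.
\end{thm}
\begin{proof}
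Existence follows from Proposition~\ref{pr:model}, Theorem~\ref{thm:strict} and Remark~\ref{rem:S}. Given such an order, $\bar w$ solves $\Gamma^*$ in $F_2$. Let $\theta\colon M_0\to G$ be given by Theorem~\ref{thm:strict}, and let $c_m\in M_0$ be the value at $\bar w$ of $[u_{n_m},e]$, read as a monoid word in the variables of $\Gamma$. The sequence $(c_m)_{m\in\omega}$ is computable. By Proposition~\ref{pr:sound}, $\theta(c_m)>1$ for $m\in X$ and $\theta(c_m)<1$ for $m\in Y$. As $\theta$ is weakly increasing, $\set{m:c_m>1}$ contains $X$ and is disjoint from $Y$.
\end{proof}

In other words, computable orders are not dense in the space of orders of $F_2$.

The construction in Lemma~\ref{lemma:neumann} raises the derived length by at most two, so two-variable identities are already undecidable in derived length five.

\begin{question}
Is it decidable whether a two-variable identity is true in all ordered groups of derived length at most three?
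\end{question}

\section{Metabelian ordered groups}\label{sec:metab}

In this section $F$ is the free metabelian group on $x_1,\dots,x_n$, and $R$ is the Laurent polynomial ring $\Z[F/F']$. We write $\bar w\in R$ for the class of $w\in F$ modulo $F'$. Conjugation makes $F'$ an $R$-module, for which we use exponential notation. Let $R^+$ be the set of non-zero elements of $R$ with non-negative coefficients. We will use two known results.

\begin{fact}[Kokorin~\cite{Kokorin}, see also~\cite{BMR}]\label{fact:kokorin}
If a metabelian group admits an order, then each of its bi-invariant partial orders extends to an order.
\end{fact}

\begin{fact}[\cite{EMT}, see also~\cite{DongLoops}]\label{fact:emt}
There is an algorithm which, given $n$, $m$ and finitely many elements of $R^m$, decides whether the submodule they generate meets $(R^+)^m$.\footnote{The original statement has real coefficients. This makes no difference: once the supports of the desired vector and of the multipliers expressing it are fixed, we are left with a homogeneous system of linear equations and strict inequalities over $\Z$.}
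\end{fact}

\subsection{Balanced tuples}

\begin{defin}
A non-empty tuple $(w_1,\dots,w_m)$ from $F$ is \emph{balanced} iff $1$ is a product of conjugates of the $w_i$ in which every index $i$ is used at least once.
\end{defin}

Fix a tuple $(w_1,\dots,w_m)$, let $H$ be its normal closure, and put $D\coloneqq[H,H][H,F']\subseteq F'$. The group $H/D$ is abelian and centralised by $F'$, so it is an $R$-module.

\begin{lemma}\label{lemma:D}
\leavevmode
\begin{enumerate}
\item\label{point:D1} The subgroup $[H,F']$ consists of the products $\prod_ia_i^{1-\bar w_i}$ with $a_i\in F'$.
\item\label{point:D2} Modulo $[H,F']$, the commutator map on $H$ has values central in $H$, is bilinear, and depends only on the classes of its arguments modulo $F'$. In particular, $D/[H,F']$ is generated by the $[w_i,w_j]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h\in H$ and $a\in F'$ we have $[h,a]=a^{1-\bar h}$. Since $\bar h$ lies in the group generated by the $\bar w_i$, the element $1-\bar h$ lies in the ideal generated by the $1-\bar w_i$. This proves~\ref{point:D1}. For~\ref{point:D2}, observe that $H\cap F'$ contains $[H,H]$ and is central in $H$ modulo $[H,F']$, and that $H/(H\cap F')$ is generated by the $w_i$.
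\end{proof}

Let $\phi\colon R^m\to H/D$ be the $R$-linear map sending the $i$-th standard basis vector $\mathbf e_i$ to the class of $w_i$.

\begin{pr}\label{pr:balanced}
The tuple $(w_1,\dots,w_m)$ is balanced if and only if $\ker\phi$ meets $(R^+)^m$.
\end{pr}
\begin{proof}
The kernel meets $(R^+)^m$ precisely when some product $\pi$ of conjugates of the $w_i$, using every index, lies in $D$. So one direction is clear. For the other, take such a $\pi$ and select, for each $i$, one factor $c_i$ with index $i$. We correct $\pi$ in two steps, by conjugating the selected factors.

By point~\ref{point:D2} of Lemma~\ref{lemma:D}, there are $h_i\in H$ such that $\pi\inv\equiv\prod_i[w_i,h_i]$ modulo $[H,F']$. Modulo the same subgroup, $c_i^{h_i}=c_i[c_i,h_i]\equiv c_i[w_i,h_i]$, and $[w_i,h_i]$ is central in $H$. Hence, after replacing each $c_i$ by $c_i^{h_i}$, we may assume that $\pi\in[H,F']$.

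By point~\ref{point:D1}, we can now write $\pi\inv=\prod_ia_i^{1-\bar w_i}$ with $a_i\in F'$. Let $\tau_i\in F/F'$ be the class of the product of the factors to the right of $c_i$, and let $b_i\coloneqq a_i^{\tau_i\inv}$. Replacing $c_i$ by $c_i^{b_i}=c_ib_i^{1-\bar w_i}$ multiplies $\pi$ by $b_i^{(1-\bar w_i)\tau_i}=a_i^{1-\bar w_i}$, and changes none of the $\tau_j$. Doing so for every $i$ turns $\pi$ into $1$.
\end{proof}

\subsection{The threshold}

\begin{lemma}\label{lemma:kernel}
Generators of $\ker\phi$ can be computed from $w_1,\dots,w_m$.
\end{lemma}
\begin{proof}
The composition $R^m\to H/D\to F/F'$ sends $(f_i)_i$ to $\prod_i\bar w_i^{\,k_i}$, where $k_i$ is the sum of the coefficients of $f_i$. Its kernel $J$ contains $\ker\phi$. As an $R$-module, $J$ is generated by the vectors $(\bar x_l-1)\mathbf e_i$ together with a basis of the lattice $\set{k\in\Z^m:\prod_i\bar w_i^{\,k_i}=1}$, which is computable. The map $\phi$ sends these generators to the classes of explicit elements of $F'$, namely $[w_i,x_l]$ and $\prod_iw_i^{k_i}$. So it suffices to find the $R$-linear relations between finitely many given elements of $F'/D$.

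By Lemma~\ref{lemma:D}, the module $D$ is generated by the $[w_i,w_j]$ and the $[x_j,x_l]^{1-\bar w_i}$. The Magnus embedding~\cite{Magnus} gives a computable injective $R$-linear map $F'\to R^n$. Our task is thereby reduced to finding generators for the solutions of a homogeneous linear system over $R$, which can be done with Gr\"obner bases, see~\cite[Chapter~4]{AL}.
\end{proof}

\begin{thm}\label{thm:threshold}
The equational theory of ordered groups of derived length at most $d$ is decidable if and only if $d\le2$.
\end{thm}
\begin{proof}
For $d\ge3$ apply Corollary~\ref{co:list}, and for abelian groups see~\cite{Weispfenning}. Let $d=2$.

An identity $p=q$ fails at a tuple if and only if $pq\inv\vee qp\inv>1$ there. By the distributive laws, this term can be effectively rewritten as a maximum of minima of group words. So, by Lemma~\ref{lemma:free}, it is enough to decide whether a finite non-empty $S\subseteq F$ is positive in some order of $F$.

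If some non-empty subset of $S$ is balanced, there is no such order. Otherwise, the non-empty products of conjugates of elements of $S$ form a conjugation-invariant subsemigroup avoiding $1$. This is the set of positive elements of a bi-invariant partial order, which extends to an order by Fact~\ref{fact:kokorin}. Finally, whether a given subset of $S$ is balanced is decidable by Proposition~\ref{pr:balanced}, Lemma~\ref{lemma:kernel} and Fact~\ref{fact:emt}.
\end{proof}

\end{document}
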